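\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Search-to-decision reduction for quasi-cyclic codes\\ with logarithmic loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce the decoding of random binary quasi-cyclic codes to the problem of distinguishing
their noisy codewords from random words. The reduction runs in polynomial time for every prime
block length $n$, including the lengths used in HQC and BIKE. A distinguisher for $t=O(\sqrt n)$
errors per block yields a decoder for $\Omega(t/\log n)$ errors per block and a constant number
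of blocks. For $t\le n^{1/2-\gamma}$ and polynomially many blocks, only a constant factor is lost.
\end{abstract}

\section{Introduction}

For random linear codes, recognising a noisy codeword is as hard as decoding it.

\begin{thm}
Let $H$ be a uniformly random binary matrix with $N$ columns and fewer than $N$ rows, and let
$e\in\F_2^N$ be a random vector of weight $t$. Suppose that an algorithm $D$ distinguishes $(H,He)$
from a uniform pair with advantage $\varepsilon$. Then, given $(H,He)$ and access to $D$, a vector
of weight $t$ with syndrome $He$ can be found in time polynomial in $N/\varepsilon$, with
probability polynomial in $\varepsilon/N$.
\end{thm}

This is due to Fischer and Stern \cite{FS}, whose proof applies the Goldreich-Levin theorem \cite{GL}
and depends on the independence of the entries of $H$. Such reductions matter in cryptography because
security proofs need the decision problem to be hard, whereas cryptanalysis mostly studies the search problem.

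Efficient schemes replace $H$ by a matrix made of $n\times n$ circulant blocks, so that the code is
quasi-cyclic. Examples are BIKE \cite{BIKE} and HQC \cite{ABDGZ,HQC}, which NIST selected for
standardisation in 2025. With an arbitrary number of blocks, the problem is a case of Ring-LPN \cite{HKLPP}.
Finding an analogue of Theorem 1.1 for these codes is a long-standing open problem, see \cite{BCD1} for
its history. One would like a reduction which
\begin{itemize}
\item applies when $n$ is prime and $2$ is primitive modulo $n$, as in HQC and BIKE,
\item covers errors of fixed weight of order $\sqrt n$,
\item changes the error weight as little as possible,
\item needs few blocks.
\end{itemize}

The first reduction for structured codes was found by Bombar, Couvreur and Debris-Alazard \cite{BCD1},
and it was carried over to abelian group algebras in \cite{BCCD}. Following the lattice argument of
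\cite{LPR}, it guesses the secret modulo one irreducible factor of $X^n-1$ and reaches the other
factors by automorphisms. Its cost therefore grows like $2^d$, where $d$ is the order of $2$ modulo $n$.
In HQC and BIKE one has $d=n-1$, and the reduction gives nothing. Frelot, Gaborit and Z\'emor \cite{FGZ}
have recently proposed different block lengths for HQC, with small $d$, in order to obtain a reduction
from a search problem with polynomially many blocks. They point out that the resulting splitting of
$X^n-1$ might itself enable attacks.

A second approach comes from the work of Peikert, Regev and Stephens-Davidowitz \cite{PRS} on lattices.
One adds noise to the input and observes how the acceptance probability of the distinguisher reacts
when the hidden error is modified. It was adapted to unstructured codes in \cite{BCD2},
where the structured case was left open.

We give a polynomial-time reduction for all primes $n$, whatever the factorisation of $X^n-1$.
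For distinguishers with inverse polynomial advantage, it turns the error weight $t=O(\sqrt n)$
into $\Omega(t/\log n)$ and a constant number of blocks into a constant number of blocks.
Consequently, the asymptotic IND-CPA security of HQC follows from a search assumption over the ring which
HQC actually uses. If $t\le n^{1/2-\gamma}$ and polynomially many blocks are allowed,
the weight drops by a constant factor only.

The reduction does not preserve the parameters exactly. Besides the loss in the weight, the number
of blocks depends on the exponent of the advantage, and our constants are too large to say anything
about the standardised parameter sets. We do not know whether the weight and the number of blocks can both be kept unchanged.

\section{Quasi-cyclic codes}

Throughout, $n\ge7$ is a prime and $R=\F_2[X]/(X^n-1)$ is identified with $\F_2^n$.
Let $I\subset R$ be the ideal of the words of even weight. It is a product of $(n-1)/d$ fields
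with $2^d>n$ elements each, and $R\cong I\times\F_2$. We work with $I$, because
the factor $\F_2$ only records parities.

A \emph{sample} with secret $s\in I$ is a pair $(a,as+e)$, where $a\in I$ is uniform and $e\in R$ is
a random error. Thus $m$ independent samples with the same secret form a noisy codeword of a
random quasi-cyclic code with $m$ blocks. We write them again as $(a,as+e)$, now with $a\in I^m$ and $e\in R^m$.
The secret is uniform in $I$. The \emph{search problem} is to find $s$.
The \emph{decision problem} is to distinguish
\begin{equation}\label{eq:decision}
(a,\,as+e)\qquad\text{from}\qquad (a,\,c+e),
\end{equation}
where $c\in I^m$ is uniform and independent of $(a,e)$. The word $c+e$ is uniform apart from the parities
of its blocks, which have the same distribution on both sides. The \emph{advantage} of a distinguisher
is the absolute difference of its two acceptance probabilities.

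For $x\ge0$, let $\nu_x$ be the distribution of a word whose coordinates are independent and equal to one
with probability
$$
p(x)=\frac{1-e^{-2x}}2 .
$$
Then $\nu_x*\nu_{x'}=\nu_{x+x'}$, and $x/2\le p(x)\le x$ for $x\le 1/2$.
An error has \emph{level} $t$ if its distribution is $\nu_{t/n}$. Equivalently, each block is the sum of
$N$ independent random unit vectors, where $N$ is a Poisson variable with mean $t$.
As usual, we disregard the exponentially small rounding errors made in sampling from $\nu_x$.

\begin{thm}\label{thm1}
Let $m\ge1$ and $1\le K\le n$ be integers, let $1\le t\le n$ and let $\varepsilon\in(0,1]$. Put
$$
\Theta=\frac{mn}{\varepsilon},\qquad \lambda=\Theta^{6/K},\qquad
\ell=\Bigl\lceil\frac{27\ln\Theta}{\ln n}\Bigr\rceil
$$
and suppose that
\begin{equation}\label{eq:cond}
\frac{\lambda t}{K}\le\frac{\sqrt n}{200}.
\end{equation}
Let $D$ have advantage at least $\varepsilon$ for $m$ samples with errors of level $t$.
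Then a randomised algorithm with oracle access to $D$ solves the search problem for
$$
M=\lceil320\lambda\rceil\,m(\ell+1)\quad\text{samples with errors of level}\quad t'=\frac{t}{2K(\ell+1)}
$$
with probability at least $2/3$, in time polynomial in $\Theta$.
\end{thm}

Suppose that $m$ and $1/\varepsilon$ are polynomial in $n$, so that $\ell=O(1)$. Two choices of $K$
satisfy \eqref{eq:cond} for large $n$.
\begin{itemize}
\item If $t=O(\sqrt n)$, take $K=\lceil\ln\Theta\rceil$. Then $\lambda\le e^6$, $M=O(m)$ and $t'=\Omega(t/\log n)$.
\item If $t\le n^{1/2-\gamma}$ with fixed $\gamma>0$, take a constant $K$ with $\lambda\le n^{\gamma/2}$.
Then $M=O(mn^{\gamma/2})$ and $t'=\Omega(t)$.
\end{itemize}
The first case extends to errors which are uniform among the words of a prescribed weight.

\begin{cor}\label{cor1}
For all $m,A,C\ge1$ there are constants $M$ and $c_0>0$ with the following property.
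Let $t=t(n)\le C\sqrt n$ satisfy $t/\log n\to\infty$, and let $n$ be a sufficiently large prime.
Let $D$ have advantage at least $n^{-A}$ for $m$ samples with errors of fixed weights
$t_1,\dots,t_m\in[t,Ct]$. Then for every $w\le c_0t/\log n$ a polynomial-time algorithm with oracle access to $D$
solves the search problem for $M$ samples with errors of weight $w$, with probability at least $1/2$.
\end{cor}

As in \cite{PRS,BCD2}, we use $D$ to probe the hidden error $e$ after adding noise of our own.
The difficulty is that the circulant structure ties the $n$ coordinates of a block together.
The reaction of $D$ to one error bit may depend on all the others, and these cannot be resampled.
We construct from $D$ a test which fires with reasonable probability if $e_j=1$,
and only with probability about $t'/n$ if $e_j=0$. This asymmetry comes from
Bessel's inequality and the double transitivity of the affine group of $\Z_n$.
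We then flip the $j$-th bit \emph{before} running the test. If it fires, then almost certainly $e_j=0$,
and we obtain a linear equation for $s$ which is wrong with probability about $(t'/n)^2$.
For $t'\ll\sqrt n$, Gaussian elimination recovers $s$.

We need the Efron-Stein inequality \cite{ES}, in the form due to Steele \cite{S}.

\begin{lem}\label{lemES}
Let $Y_1,\dots,Y_N$ be independent and let $f=f(Y_1,\dots,Y_N)$ be square integrable. Then
$\Var f\le\sum_{l=1}^N\E\Var_{Y_l}f$, where $\Var_{Y_l}$ is the variance with all variables except $Y_l$ fixed.
\end{lem}

We also use a standard property of cyclic codes.

\begin{lem}\label{lemrank}
Let $\mathfrak j\subset R$ be an ideal and let $U\subset\Z_n$. A uniform element of $\mathfrak j$
vanishes on $U$ with probability at most $2^{-|U|\dim\mathfrak j/n}$.
\end{lem}
\begin{proof}
Choose $\dim\mathfrak j$ coordinates which are linearly independent on $\mathfrak j$. Every cyclic shift of
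this set has the same property, and some shift meets $U$ in at least $|U|\dim\mathfrak j/n$ points.
\end{proof}

To define the test, we keep the parameters of Theorem \ref{thm1} and put
$$
T=\frac tn,\qquad \delta=\frac{T}{2K},\qquad r_0=\lceil n\ln\Theta\rceil .
$$
Let $\Gamma$ be the group of the coordinate permutations of $R^m$ which move position $i$ of block $b$ to
position $\mu i+k_b$ of block $b$, where $\mu\in\Z_n^*$ and $k_1,\dots,k_m\in\Z_n$.
Consider $2mr_0$ independent random unit vectors in $R^m$, the first $2r_0$ of them in block~1, the next $2r_0$
in block~2, and so on. Let $\varrho_r$ be the distribution of the sum of the first $2r$ of them.
Both $\varrho_r$ and $\nu_x$ are $\Gamma$-invariant.

For $0\le r<mr_0$, let $b=b(r)$ be the block containing the unit vectors number $2r+1$ and $2r+2$,
and let $\xi_j$, $j\in\Z_n$, be the unit vectors of this block. For a function $f$ on $R^m$ we write
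$$
P_xf(u)=\E_{v\sim\nu_x}f(u+v),\qquad
\nabla_jf(u)=f(u+\xi_j)-\frac1n\sum_{i\in\Z_n}f(u+\xi_i).
$$
These operators commute. Given $F:R^m\to[0,1]$, an index $r$ and a number
$x\in\{T/2+h\delta:h=0,\dots,K-1\}$, we set $F_r(u)=\E_{v\sim\varrho_r}F(u+v)$ and
\begin{equation}\label{eq:test}
H=P_{T-x-\delta}F_r,\qquad z_j=\nabla_jP_\delta H,\qquad
L_j(e)=\E_{v\sim\nu_x}H(e+v)\,z_j(v).
\end{equation}

The main step is to bound the first two moments of $L_j$.

\begin{lem}\label{lem1}
Let $F:R^m\to[0,1]$ be $\Gamma$-invariant, and suppose that $|\E F(u)-\E F(c+u)|\ge\varepsilon$
for $u\sim\nu_T$ and an independent uniform $c\in I^m$. Then there are $r$, $x$ and
$\alpha\in[\Theta^{-6},1]$ such that for $e\sim\nu_\delta$ and all $j\in\Z_n$
\begin{equation}\label{eq:small}
\E L_j(e)^2\le2\delta\lambda\alpha^2
\end{equation}
and
\begin{equation}\label{eq:large}
\E L_j(e+\xi_j)=\alpha,\qquad \E L_j(e+\xi_j)^2\le4\lambda\alpha^2 .
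\end{equation}
\end{lem}

\begin{proof}
Flipping one coordinate multiplies the $\nu_y$-probability of a word by at most $1/p(y)$. Hence,
for $y>0$ and $f\ge0$,
\begin{equation}\label{eq:flip}
\E_{u\sim\nu_y}f(u+\xi_j)\le\frac1{p(y)}\,\E_{u\sim\nu_y}f(u).
\end{equation}

We begin with the choice of $r$. The sum of $2r_0$ random unit vectors of $R$ lies in $I$.
The characters of $I$ are indexed by the subsets of $\Z_n$ of size less than $n/2$.
By the Cauchy-Schwarz inequality and Parseval's identity, the total variation distance $\Delta$ between
this sum and a uniform element of $I$ satisfies
$$
4\Delta^2\le\sum_{1\le k<n/2}\binom nk\Bigl(1-\frac{2k}n\Bigr)^{4r_0}
\le(1+\Theta^{-8})^n-1\le2\Theta^{-7}.
$$
Thus $m\Delta\le\varepsilon/2$ and $|P_TF_0(0)-P_TF_{mr_0}(0)|\ge\varepsilon/2$.
We fix $r<mr_0$ such that $W=P_TF_r(0)-P_TF_{r+1}(0)$ satisfies
$$
|W|\ge\frac{\varepsilon}{2mr_0}\ge\frac1{4\Theta\ln\Theta}.
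$$
By shift invariance, $\sum_iP_TF_r(\xi_j+\xi_i)$ does not depend on $j$. Since $\xi_j+\xi_j=0$, it follows that
\begin{equation}\label{eq:W}
W=(\nabla_jP_TF_r)(\xi_j)=\E_{u\sim\nu_{T/2}}(\nabla_jP_{T/2}F_r)(u+\xi_j).
\end{equation}

To choose $x$, we consider
$$
\mathcal E(y)=\E_{u\sim\nu_y}\bigl(\nabla_jP_{T-y}F_r(u)\bigr)^2,\qquad 0\le y\le T .
$$
This quantity does not depend on $j$, is at most one, and is nondecreasing in $y$ by Jensen's inequality.
From \eqref{eq:W}, \eqref{eq:flip} and $p(T/2)\ge1/(4n)$ we get
$$
\mathcal E(T/2)\ge\frac{W^2}{4n}\ge\frac1{64\,n\,\Theta^2\ln^2\Theta}\ge\Theta^{-6},
$$
where the last step uses $\Theta\ge n\ge7$. The product of the $K$ ratios
$\mathcal E(x+\delta)/\mathcal E(x)$, taken over the admissible values of $x$, is therefore at most $\Theta^6=\lambda^K$.
We fix $x$ such that
\begin{equation}\label{eq:stable}
\alpha:=\mathcal E(x)\ge\Theta^{-6},\qquad \mathcal E(x+\delta)\le\lambda\alpha .
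\end{equation}

From now on, scalar products and norms are those of $L_2(\nu_x)$. We have $\|z_j\|^2=\alpha$ and $\sum_jz_j=0$.
As $n$ is prime, $\Gamma$ is doubly transitive on the positions of block $b$. So all the products
$\langle z_i,z_j\rangle$ with $i\ne j$ coincide, and their value must be $-\alpha/(n-1)$.
The Gram matrix of the $z_j$ then has norm $\alpha n/(n-1)$, which gives
\begin{equation}\label{eq:bessel}
\sum_{j\in\Z_n}\langle f,z_j\rangle^2\le2\alpha\|f\|^2\qquad\text{for every }f.
\end{equation}
If $f$ is invariant under the cyclic shifts of block $b$, the numbers $\langle f,z_j\rangle$ are equal
and add up to zero. Such an $f$ is therefore orthogonal to every $z_j$.
This applies to $f=\frac1n\sum_iP_\delta H(\cdot+\xi_i)$, and so
$$
\E L_j(e+\xi_j)=\langle P_\delta H(\cdot+\xi_j),z_j\rangle=\langle z_j+f,z_j\rangle=\alpha .
$$

We turn to \eqref{eq:small}. Write $e=e'+\xi_{i_1}+\dots+\xi_{i_N}$, where $e'$ is the part of $e$ outside
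block $b$, the positions $i_l$ are independent and uniform, and $N$ is Poisson with mean $n\delta$.
The function
$$
\overline H(v)=\E\bigl(H(e+v)\mid e',N\bigr)
$$
is invariant under the shifts of block $b$. Hence $L_j(e)=\langle H(e+\cdot)-\overline H,z_j\rangle$.
For a uniform position $i$ and a fixed $u$, the variance of $H(u+\xi_i)$ equals $\frac1n\sum_j(\nabla_jH(u))^2$.
We apply Lemma \ref{lemES} to $i_1,\dots,i_N$, with $v$, $e'$ and $N$ fixed, and obtain
$$
\E\|H(e+\cdot)-\overline H\|^2\le\E\bigl(N\,g(N-1)\bigr),
$$
where $g(-1)=0$ and
$$
g(k)=\frac1n\sum_{j\in\Z_n}\E\bigl(\nabla_jH(v+e'+\xi_{i_1}+\dots+\xi_{i_k})\bigr)^2,\qquad v\sim\nu_x .
$$
For a Poisson variable, $\E(Ng(N-1))=n\delta\,\E g(N)$. Moreover $\E g(N)=\mathcal E(x+\delta)$,
because $v+e\sim\nu_{x+\delta}$. Together with \eqref{eq:stable} and \eqref{eq:bessel}, this shows
$$
\sum_{j\in\Z_n}\E L_j(e)^2\le2\alpha\cdot n\delta\cdot\lambda\alpha .
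$$
The $n$ summands are equal by shift invariance, and \eqref{eq:small} follows.
Finally, \eqref{eq:small}, \eqref{eq:flip} and $p(\delta)\ge\delta/2$ give the second part of \eqref{eq:large}.
\end{proof}

It remains to evaluate $L_j$ with few samples. For this we use pairwise independent queries,
a device familiar from the theory of hard-core bits \cite{ACGS}.

\begin{proof}[Proof of Theorem \ref{thm1}]
We first symmetrise the distinguisher. On input $(a,y)\in I^m\times R^m$, the algorithm $D^*$ picks
$s'\in I$, $\mu\in\Z_n^*$ and $k_1,\dots,k_m\in\Z_n$ uniformly. With $\sigma$ denoting the ring automorphism
$X\mapsto X^\mu$, it runs $D$ on the pairs
$$
\bigl(X^{k_b}\sigma(a_b),\,X^{k_b}\sigma(y_b+a_bs')\bigr),\qquad b=1,\dots,m .
$$
If $a$ is uniform and $y=as+u$, these pairs are samples with the fresh uniform secret $\sigma(s+s')$, and
their error is the image of $u$ under a uniform element of $\Gamma$. Therefore
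$$
F(u)=\P\bigl(D^*(a,as+u)=1\bigr)
$$
does not depend on $s$ and satisfies the hypotheses of Lemma \ref{lem1}.
Let $r,x,\alpha$ be given by that lemma, let $b=b(r)$, and let $\theta$ be the integer power of two
with $\alpha/6<\theta\le\alpha/3$. For the moment we assume that $(r,x,\theta)$ is known.

\medskip\noindent\emph{The algorithm.}
Divide the samples into $B=\lceil320\lambda\rceil\le321\lambda$ batches. Each batch consists of
$\ell+1$ tuples $(a^l,y^l)\in I^m\times R^m$ with $y^l=a^ls+e^l$, $l=0,\dots,\ell$.
For $k\in\Z_n^\ell$ put
$$
a(k)=a^0+\sum_{l=1}^\ell X^{k_l}a^l,
$$
and define $y(k)$ and $e(k)$ in the same way. Then $y(k)=a(k)s+e(k)$, and $e(k)\sim\nu_\delta$
because $(\ell+1)t'/n=\delta$.

For each $j\in\Z_n$ and each $k$, draw independently $v\sim\nu_x$, $w\sim\varrho_r*\nu_{T-x-\delta}$,
$w'\sim\varrho_r*\nu_{T-x}$ and uniform elements $i\in\Z_n$, $a'\in I^m$. Compute
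$$
Y_{j,k}=D^*\bigl(a(k),y(k)+\xi_j+v+w\bigr)\cdot
\bigl(D^*(a',v+w'+\xi_j)-D^*(a',v+w'+\xi_i)\bigr).
$$
The position $j$ is \emph{accepted} in this batch if $Z_j=n^{-\ell}\sum_kY_{j,k}$ is at least $\theta$.
For each accepted position, record the linear equation
\begin{equation}\label{eq:linear}
(a^0_bs)_j=(y^0_b)_j .
\end{equation}
Solve the equations from all batches for $s\in I$. Since $n^\ell\le\Theta^{28}$ and $\lambda\le\Theta^6$,
the running time is polynomial in $\Theta$.

\medskip\noindent\emph{The estimates are accurate.}
For $i\ne i'$ in $\Z_n$, multiplication by $X^i+X^{i'}$ annihilates only the two constant words, so it is a bijection
of $I$. Hence, for $k\ne k'$, the sum $a(k)+a(k')$ is uniform in $I^m$. It depends only on $a^1,\dots,a^\ell$, and
$a(k)$ is uniform given these. Thus the $a(k)$ are uniform and pairwise independent.

Condition on $s$ and on all errors. For fixed $j$, the variables $Y_{j,k}\in[-1,1]$ are pairwise independent,
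and by \eqref{eq:test} their means are $L_j(e(k)+\xi_j)$. So $Z_j$ has variance at most $n^{-\ell}\le\Theta^{-27}$ and mean
$$
\Lambda_j=n^{-\ell}\sum_kL_j(e(k)+\xi_j).
$$
By Chebyshev's inequality, $|Z_j-\Lambda_j|\le\alpha/12$ for all $j$ and all batches, except with probability
\begin{equation}\label{eq:fail1}
144\,Bn\,\Theta^{12-27}\le144\cdot321\,\Theta^{-8}<0.01 .
\end{equation}
In that case every position with $\Lambda_j\ge\alpha/2$ is accepted, and every accepted position has $\Lambda_j\ge\alpha/12$.

\medskip\noindent\emph{The equations are correct.}
Equation \eqref{eq:linear} is false exactly on the event $\mathcal A_j=\{(e^0_b)_j=1\}$.
Its probability is $q=p(t'/n)\le\delta/28$, as $\ell\ge27$. The substitution $e^0\mapsto e^0+\xi_j$ and \eqref{eq:small} give
$$
\E\bigl(\mathbf 1_{\mathcal A_j}L_j(e(k)+\xi_j)^2\bigr)
=\frac q{1-q}\,\E\bigl((1-\mathbf 1_{\mathcal A_j})L_j(e(k))^2\bigr)\le4q\delta\lambda\alpha^2 .
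$$
By convexity, the same bound holds for $\E(\mathbf 1_{\mathcal A_j}\Lambda_j^2)$.
Hence $\mathcal A_j$ and $\Lambda_j\ge\alpha/12$ occur together with probability at most $576q\delta\lambda$.
By \eqref{eq:cond}, the sum over all positions and batches is at most
\begin{equation}\label{eq:fail2}
\frac{321\cdot576}{28}\,\lambda^2\delta^2n
=\frac{321\cdot576}{28}\cdot\frac{(\lambda t/K)^2}{4n}<0.05 .
\end{equation}

\medskip\noindent\emph{The equations determine $s$.}
By \eqref{eq:large}, $\E\Lambda_j=\alpha$ and $\E\Lambda_j^2\le4\lambda\alpha^2$. The Cauchy-Schwarz inequality gives
$$
\alpha\le\frac\alpha2+\bigl(4\lambda\alpha^2\,\P(\Lambda_j\ge\alpha/2)\bigr)^{1/2},
\qquad\text{so}\qquad \P(\Lambda_j\ge\alpha/2)\ge\frac1{16\lambda}.
$$
Let $U_i$ be the set of positions with $\Lambda_j\ge\alpha/2$ in the $i$-th batch. Then $S=\sum_i|U_i|/n$
is a sum of independent variables in $[0,1]$, with $\E S\ge20$ and $\Var S\le\E S$. Therefore
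\begin{equation}\label{eq:fail3}
\P(S<4)\le\frac{\E S}{(\E S-4)^2}<0.08 .
\end{equation}
The sets $U_i$ depend on the errors only. Fix the errors so that $S\ge4$. If $s'\in I\setminus\{0\}$
generates the ideal $\mathfrak j$, then the words $a^0_bs'$ of the $B$ batches are independent and uniform in $\mathfrak j$.
By Lemma \ref{lemrank}, they all vanish on their sets $U_i$ with probability at most $2^{-4\dim\mathfrak j}$.
The probability that this happens for some $s'\ne0$ is at most
\begin{equation}\label{eq:fail4}
\sum_{0\ne\mathfrak j\subset I}2^{-3\dim\mathfrak j}=(1+2^{-3d})^{(n-1)/d}-1\le e^{1/n^2}-1<0.03 .
\end{equation}

Adding \eqref{eq:fail1}--\eqref{eq:fail4}, we see that the algorithm returns $s$ with probability at least $0.83$.

Finally, there are only polynomially many candidates for $(r,x,\theta)$, and we can generate instances of the search
problem with known solution ourselves. In polynomial time, and with probability $0.99$, we can thus estimate
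the success probabilities of all candidates up to $0.02$. We run the algorithm with the best one.
\end{proof}

Errors of fixed weight need a further argument. The signed advantage of $D$ may oscillate with the weight and cancel
when the weight is random. We remove the cancellation by passing to quadratic statistics.

\begin{lem}\label{lem2}
Let $D$ have advantage at least $\varepsilon$ for $m$ samples with errors of weights $t_1,\dots,t_m\in[t,t^*]$,
where $t\ge4\log_2(1/\varepsilon)$. Let $\kappa$ be an integer with
$$
1\le\kappa\le\min\Bigl\{\frac t4,\frac n{8mt^*}\Bigr\}.
$$
Then there is an explicit list of at most $(n+1)^m+1$ distinguishers, each making four calls to $D$,
one of which has advantage at least $\varepsilon^2/(16(4n+4)^m)$ for $m$ samples with errors of level $\kappa$.
\end{lem}

\begin{proof}
Let $\Pi$ be the coset of $I^m$ on which the blocks have the parities of $t_1,\dots,t_m$. Put
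$$
f_a(y)=\mathbf 1_\Pi(y)\,\bigl(\P(D(a,y+as)=1)-\P(D(a,y+c)=1)\bigr),
$$
where $s\in I$ and $c\in I^m$ are uniform. Then $f_a(y+as)=f_a(y)$ for all $s\in I$, and $\E_cf_a(y+c)=0$.
Let $v$ be the sum of $\kappa$ independent random unit vectors in each block, let $z\in R^m$ be uniform, and define
$$
G_a(y)=\E_vf_a(y+v),\qquad Q_a(y)=\E_zf_a(z)f_a(z+y).
$$
Two calls to $D$ give an unbiased estimate of $f_a(y)$ with values in $[-1,1]$. So four calls give such an estimate $Y$ of
$G_a(y)^2$ or of $Q_a(y)$. If we accept with probability $(1+Y)/2$, the advantage is half the gap between the means of the
statistic on the two sides of \eqref{eq:decision}. We show that one of these gaps is large.

Let $\psi(w)=\E f_a(u)$, where $a$ is uniform and $u$ is uniform with block weights $w=(w_1,\dots,w_m)$.
Among all $w$ with $0\le w_b\le t_b$, fix one which maximises $2^{(w_1+\dots+w_m)/2}|\psi(w)|$.
As $|\psi(t_1,\dots,t_m)|\ge\varepsilon$ and $|\psi|\le1$, we have $|\psi(w)|\ge\varepsilon$ and
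$w_b\ge t_b-2\log_2(1/\varepsilon)\ge2\kappa$.

Let $u$ be uniform with block weights $w_b-\kappa$, and add the unit vectors of $v$ to it one at a time.
Let $J_b$ count the steps in block $b$ which turn a one into a zero, and put $|J|=\sum_bJ_b$.
Given $J$, the word $u+v$ is uniform with block weights $w-2J$, and $|\psi(w-2J)|\le2^{|J|}|\psi(w)|$ by the choice of $w$.
Each of the $m\kappa$ steps is counted with conditional probability at most $t^*/n$. Hence
$\P(J=0)\ge7/8$ and $\E2^{|J|}\le e^{1/8}$, and so
\begin{equation}\label{eq:G}
|\E G_a(u)|=|\E\psi(w-2J)|\ge\bigl(2\P(J=0)-\E2^{|J|}\bigr)|\psi(w)|\ge\varepsilon/2 .
\end{equation}

Since $p(\kappa/n)\le(w_b-\kappa)/n<1/2$, we can add independent noise to an error of level $\kappa$
so that its coordinates in block $b$ equal one with probability $(w_b-\kappa)/n$. The most likely weight of this block
is then $w_b-\kappa$, and it has probability at least $1/(n+1)$. After adding this noise, by \eqref{eq:G}, the mean of $G_a(y)^2$
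on the left-hand side of \eqref{eq:decision} is at least
$$
\eta=\frac{\varepsilon^2}{4(n+1)^m}.
$$
On the right-hand side it is at most $2^m\,\E_a\|G_a\|_2^2$, where the norm refers to the uniform distribution on $R^m$.
If this is at most $\eta/2$, we obtain advantage $\eta/4$. The list contains one such distinguisher for each possible $w$.

Otherwise $\E_a\|G_a\|_2^2>2^{-m-1}\eta$, and we use $Q_a$ without additional noise. Its mean on the right-hand side of \eqref{eq:decision}
is zero. Let $\widehat f_a(S)$, $S=(S_1,\dots,S_m)$ with $S_b\subset\Z_n$, be the Walsh coefficients of $f_a$. As $f_a$ is supported on $\Pi$,
their absolute values do not change when some $S_b$ is replaced by its complement. Therefore
\begin{align*}
\|G_a\|_2^2&=2^m\sum_{|S_1|,\dots,|S_m|<n/2}\widehat f_a(S)^2\prod_{b=1}^m\Bigl(1-\frac{2|S_b|}n\Bigr)^{2\kappa}\\
&\le2^m\sum_S\widehat f_a(S)^2\prod_{b=1}^me^{-2\kappa|S_b|/n}
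=2^m\,\E_{u\sim\nu_{\kappa/n}}Q_a(u).
\end{align*}
Thus the mean of $Q_a(y)$ on the left-hand side of \eqref{eq:decision} is at least $2^{-2m-1}\eta$, and the advantage is at least $2^{-2m-2}\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Apply Lemma \ref{lem2} with $\varepsilon=n^{-A}$, $t^*=Ct$ and the largest admissible $\kappa$. Since $t\le C\sqrt n$, we have $\kappa=\Omega(t)$.
By simulation, we select from the list a distinguisher with advantage $n^{-O(1)}$, up to a failure probability $o(1)$.
Theorem \ref{thm1} with $K=\lceil\ln\Theta\rceil$ then solves the search problem for $O(1)$ samples with errors of a level $t'$ of order $t/\log n$.

Now let the errors have weight $w\le t'/2$. For each sample, draw a Poisson variable $N$ with mean $t'$ and add $\max\{N-w,0\}$
random unit vectors. The total variation distance of the new error from one of level $t'$ is at most
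$w^2/n+\P(N<w)=o(1)$. So the success probability is at least $2/3-o(1)$.
\end{proof}

\begin{rem}
(i) In HQC, $2$ is primitive modulo $n$, and so $I$ is a field. Let $\pi:R\to I$ be the projection.
From $m$ samples with $a_m\ne0$ one computes $h_b=a_b/a_m$ and $\pi(y_b)+h_b\pi(y_m)$ for $b<m$.
This maps the two sides of \eqref{eq:decision} to the syndromes $\pi(e_b)+h_b\pi(e_m)$ and to uniform elements of $I$, respectively.
The parities, which $\pi$ forgets, can be supplied separately when the error weights are fixed.
Hence the cases $m=2$ and $m=3$ of Corollary \ref{cor1} cover the two decisional syndrome decoding problems with parity
on which the IND-CPA security of HQC is based \cite{HQC}. For weights of order $\sqrt n$, it thus suffices to assume that
the search problem with weight $\lfloor\sqrt n/\log^2n\rfloor$, say, is hard for every constant number of blocks.
For BIKE, the case $m=2$ covers the syndrome decoding assumption, after conditioning on the weights of the two blocks.
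It does not cover the separate assumption that the public key of BIKE is pseudorandom.

(ii) Lemma \ref{lem1} does not extend to all composite $n$. Let $\Z_n$ have a proper subgroup of large order $k$, let $m=1$ and $T=1/k$,
and let $F(u)$ be the proportion of its cosets on which $u$ has even weight. This function satisfies the hypotheses with a constant $\varepsilon$.
However, $L_j(e)$ depends only on the parities of $e$ on the cosets, and therefore
$$
\E L_j(e)^2\ge p(k\delta)\,\E L_j(e+\xi_j)^2 .
$$
So \eqref{eq:small} and \eqref{eq:large} are incompatible once $k>4\lambda$.

(iii) Condition \eqref{eq:cond} was used only in \eqref{eq:fail2}. Without it, $O(1+\lambda^2t^2/(K^2n))$ of the
recorded equations may be false, and one can try all ways of discarding that many. Let $t=O(\sqrt n)$, let $\Theta$ be polynomial in $n$,
and let $\gamma>0$. For a sufficiently large constant $K$, this produces in time $\exp(n^\gamma)$ a list which contains $s$ with probability
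at least $2/3$. With this running time, the loss in the error level is a constant factor also at $t=\sqrt n$.
\end{rem}

\end{document}
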